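# Gradient regularity for parabolic systems without Uhlenbeck structure: estimates in the plane and singularities in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider systems $u_t-\operatorname{div}\mathcal A(\nabla u)=g$, where $\mathcal A$ is any monotone vector field with the growth and degeneracy of the $p$-Laplacian, $1<p<\infty$, and $|g|$ is bounded by a function $f$ independent of time. In two space dimensions we bound $\nabla u$ pointwise by an elliptic potential of $f$. We prove that $\nabla u$ is continuous when $f\in L^{2,1}$, and Hölder continuous when $f\in L^s$ with $s>2$. No radial, variational or differentiable structure is required of $\mathcal A$. In three dimensions we construct a gradient flow of a smooth uniformly convex functional which starts from smooth data and whose gradient becomes discontinuous in finite time.

## 1. Introduction

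This paper concerns weak solutions $u:\Omega_T\to\mathbb R^N$ of

$$
u_t-\operatorname{div}\mathcal A(\nabla u)=g(x,t),\qquad |g(x,t)|\le f(x), \tag{1.1}
$$

where $\Omega\subset\mathbb R^n$ is bounded and open and $\Omega_T=\Omega\times(0,T)$. We assume only that $\mathcal A(0)=0$ and

$$
\begin{aligned}
\langle \mathcal A(\xi)-\mathcal A(\xi'),\xi-\xi'\rangle&\ge\Lambda_0(\mu+|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\
|\mathcal A(\xi)-\mathcal A(\xi')|&\le\Lambda_1(\mu+|\xi|+|\xi'|)^{p-2}|\xi-\xi'|
\end{aligned}\tag{1.2}
$$

for $\xi\ne\xi'$, with $1<p<\infty$, $0\le\mu\le1$ and $\Lambda_0,\Lambda_1>0$. The case of main interest is $\mu=0$. An example is $\mathcal A(\xi)=\langle\mathbb B\xi,\xi\rangle^{(p-2)/2}\mathbb B\xi$, with $\mathbb B$ any symmetric positive definite operator on $\mathbb R^{N\times n}$.

For $\mathcal A(\xi)=|\xi|^{p-2}\xi$, Adimurthi and Kim [2] bounded $\nabla u$ by elliptic potentials of $f$, and suggested that more general vector fields could be treated. Their argument rests on the Lipschitz and Hölder estimates of DiBenedetto and Friedman [10] for the homogeneous system. Those estimates use the Uhlenbeck structure, in which $\mathcal A(\xi)$ is $\xi$ times a function of $|\xi|$. We show that this structure is unnecessary when $n=2$. When $n\ge3$, we show that without it even a smooth solution can become singular.

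### 1.1. Discussion about everywhere regularity

For $\mu=0$ and $p\neq2$, Hölder continuity of the gradient is known for scalar equations and for Uhlenbeck systems; see [10] and the recent works [4, 6]. For general systems there are gradient integrability estimates [3]. There is also partial regularity if $\mathcal A$ is asymptotically of Uhlenbeck type at the origin [5, 7, 25].

In the plane, Nečas and Šverák [24] proved everywhere regularity for general systems with $p=2$. Frehse and Seregin [15] treated $p$-growth with the non-degenerate ellipticity $(1+|\nabla u|)^{p-2}$; see [8, 17] for related non-degenerate problems with symmetric gradients. To our knowledge, the degenerate and singular cases have remained open.

The classical method differentiates the system in time. Its local energy estimate contains $\iint|\nabla u|^{p-2}|u_t|^2$. For $p\le 3/2$ this is infinite even for the $p$-caloric function $t+\frac{p-1}{p}|x_1|^{p/(p-1)}$. For $p>2$ the differentiated system loses parabolicity where $\nabla u=0$.

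We work with finite time differences instead. A difference of step $h$ has almost decreasing local $L^2$ norm over intervals of length $h^{1-\gamma}$. The parallelogram law then allows us to pass from $h$ to $h/2$ with a summable error. The resulting estimate is scale invariant precisely when $n=2$. It shows that the solution is almost stationary at all but a bounded number of scales in a long range, and at those scales elliptic regularity applies.

Higher order time differences have been used for degenerate systems in [8, 14]. We also use the shifted growth functions of [11], and we measure oscillation in terms of the flux, as in [13].

### 1.2. Gradient potential estimates

Kuusi and Mingione [18, 19] obtained borderline criteria for gradient continuity for the $p$-Laplace system. For general elliptic systems, potentials enter through partial regularity criteria [9, 20]. Our decay estimate is uniform over all slopes, so a single iteration gives an everywhere potential estimate for (1.1) in the plane. It yields the Lorentz condition $f\in L^{2,1}$, which is already the borderline condition for the Poisson equation.

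### 1.3. Formation of singularities

For $n\ge3$, Šverák and Yan [27, 28] constructed singular minimizers of smooth uniformly convex functionals. These are stationary solutions, so they are singular from the start. Singularities that form in finite time are known for coefficients depending on $(x,t)$ or on $u$ [22, 26], and irregular solutions are known for quasiconvex integrands [23]. We know of no earlier example of a singularity forming from smooth data in the gradient flow of a smooth uniformly convex integral $\int F(\nabla u)\,dx$.

Our example becomes a multiple of the map of [27] at the singular time. It uses the similarity variable of [26] and the convex extension method of [27].

## 2. Main Theorems

In the plane, the scaling deficit $d$ and the exponent $q$ of our potential are

$$
d=\begin{cases}\frac p2&p\ge2,\\[2pt] \frac{p}{2(p-1)}&p<2,\end{cases}
\qquad
q=\begin{cases}\text{any fixed number in }(1,2)&p\ge2,\\[2pt] \frac{2p}{3p-2}&p<2.\end{cases}
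$$

Note that $1<q<2$ in both cases. We extend $f$ by zero and set

$$
\mathbf F(x,r)=r\Big(\frac1{|B_r|}\int_{B_r(x)}|f|^q\Big)^{1/q},\qquad
\mathbf P(x,R)=\int_0^R\mathbf F(x,r)\,\frac{dr}r .
$$

For $z_0=(x_0,t_0)$ we write $Q_R(z_0)=B_R(x_0)\times(t_0-R^2,t_0)$.

**Theorem 2.1.** *Let $n=2$, $N\ge1$ and $1<p<\infty$. Let $u$ be a weak solution of (1.1) under (1.2), with $f\in L^s(\Omega)$ for some $s>2$. Then $\nabla u$ is locally Hölder continuous in $\Omega_T$, with an exponent depending only on $N,p,\Lambda_0,\Lambda_1,s$.*

**Theorem 2.2.** *Let $n=2$, $N\ge1$ and $1<p<\infty$. Let $u$ be a weak solution of (1.1) under (1.2), with $f\in L^q(\Omega)$. For almost every $z_0$ and every $R$ with $Q_{2R}(z_0)\Subset\Omega_T$,*

$$
|\nabla u(z_0)|\le C\Big(\frac1{|Q_R|}\iint_{Q_R(z_0)}(1+|\nabla u|)^p\Big)^{d/p}+C\,\mathbf P(x_0,2R)^{1/(p-1)}, \tag{2.1}
$$

*where $C=C(N,p,q,\Lambda_0,\Lambda_1)$. If $\sup_{x\in\Omega}\mathbf P(x,R)\to0$ as $R\to0$, then $\nabla u$ is continuous in $\Omega_T$.*

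**Corollary 2.3.** *In the setting of Theorem 2.2, if $f\in L^{2,1}(\Omega)$, then $\nabla u$ is continuous in $\Omega_T$.*

For $p<2$, estimate (2.1) is the planar estimate of [2], now for every system satisfying (1.2). For $p\ge2$, the potentials in [2] are of Wolff type and use $L\log L$ or $L^1$ averages. Ours sums the scales linearly but uses $q>1$; we do not treat $q=1$.

The restriction to two dimensions is necessary, even for smooth data.

**Theorem 2.4.** *Let $n=3$, $N=5$ and $1<p<\infty$. There are $F\in C^\infty(\mathbb R^{5\times3})$ and $C>0$ with*

$$
C^{-1}(1+|\xi|)^{p-2}|\zeta|^2\le D^2F(\xi)[\zeta,\zeta]\le C(1+|\xi|)^{p-2}|\zeta|^2, \tag{2.2}
$$

*and a solution of $u_t=\operatorname{div}DF(\nabla u)$ in $\mathbb R^3\times(-\infty,0)$, such that:*

1. *$u$ is smooth in $(\mathbb R^3\times(-\infty,0])\setminus\{(0,0)\}$, and $\nabla u$ is bounded;*
2. *identifying $\mathbb R^5$ with the symmetric trace-free $3\times 3$ matrices, there is $c>0$ with*
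$$u(x,0)=c\Big(\frac{x\otimes x}{|x|}-\frac{|x|}3I\Big).$$

*In particular, $\nabla u$ has no continuous extension to $(0,0)$.*

**Remark 2.5.** The field $\mathcal A=DF-DF(0)$ satisfies (1.2) with $\mu=1$. For $p=2$, the integrand $F$ is uniformly convex with bounded Hessian. On $B_1\times(-1,0)$, the map $u$ is the unique weak solution of a Cauchy–Dirichlet problem with smooth data. Adding idle variables and zero components gives examples for all $n\ge3$ and $N\ge5$, because Lemma 8.2 below holds in any ambient dimension.

## 3. Notations and Definitions

In Sections 3–7 we take $n=2$. Constants, including those implicit in $\lesssim$ and $\approx$, depend only on $N,p,\Lambda_0,\Lambda_1$, and in Section 7 also on $q$. We put

$$m=\max\{p,2\},\qquad \vartheta=2^{-1/(2m^2)}.$$

### 3.1. Structure of the operator and notion of solution

A weak solution in a cylinder $U\times(t_1,t_2)$ is a distributional solution belonging to $C([t_1,t_2];L^2(U))\cap L^p(t_1,t_2;W^{1,p}(U))$. Testing with the solution or its differences is justified by Steklov averages. The Dirichlet and Cauchy–Dirichlet problems used below are solvable by monotone operator theory [21, Chapter 2].

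Set

$$V(\xi)=(\mu+|\xi|)^{\frac{p-2}2}\xi,\qquad \psi_\xi(\ell)=(\mu+|\xi|+\ell)^{p-2}\ell .$$

The map $V$ is a homeomorphism of $\mathbb R^{N\times2}$. By (1.2) and the standard inequalities for $V$ (see [11]),

$$
\begin{gathered}
|\mathcal A(\xi)-\mathcal A(\xi')|\approx\psi_\xi(|\xi-\xi'|),\\
\langle\mathcal A(\xi)-\mathcal A(\xi'),\xi-\xi'\rangle\approx|V(\xi)-V(\xi')|^2\approx\psi_\xi(|\xi-\xi'|)\,|\xi-\xi'|.
\end{gathered}\tag{3.1}
$$

Each $\psi=\psi_\xi$ is an increasing bijection of $[0,\infty)$, and for every $K>0$,

$$\min\{K,K^{p-1}\}\psi(\ell)\le\psi(K\ell)\le\max\{K,K^{p-1}\}\psi(\ell).\tag{3.2}$$

Separating the cases $\ell'\le K\ell$ and $\ell'>K\ell$ gives

$$\psi(\ell)\ell'\le K\psi(\ell)\ell+\max\{K^{-1},K^{1-p}\}\,\psi(\ell')\ell'.\tag{3.3}$$

### 3.2. Intrinsic cylinders

**Definition 3.1.** The *intrinsic cylinder* with vertex $z_0$, radius $r$, slope $\xi$ and level $\lambda>0$ is

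$$\mathcal Q=B_r(x_0)\times(t_0-H,t_0),\qquad\text{where } E=\psi_\xi(\lambda),\quad H=\frac{r^2\lambda}E .$$

These parameters are regarded as part of $\mathcal Q$. We call $E$ the *flux level*. The *excess* of $u$ is

$$\Theta(u,\mathcal Q)=\frac1{E^2H^2}\iint_{\mathcal Q}|V(\nabla u)-V(\xi)|^2 .$$

**Definition 3.2.** An intrinsic cylinder $\mathcal Q'$ with the same vertex is an *$M$-successor* of $\mathcal Q$ if

$$
\frac1M\le\frac{r'}r\le\vartheta,\quad \frac1M\le\frac{H'}H\le\vartheta,\quad \frac1M\le\frac{E'}E\le M,\quad |\mathcal A(\xi')-\mathcal A(\xi)|\le ME .
$$

A chain of $j$ such steps produces an $M'$-successor, with $M'=M'(M,j)$.

**Lemma 3.3.** *Let $K\ge2$ and $1\le\Gamma\le K^{1/m}$. Let $\mathcal Q'$ have the same vertex and slope as $\mathcal Q$, with $E'=KE$ and $H'=\Gamma H/K$. Then $\mathcal Q'$ is an $M(K,p)$-successor of $\mathcal Q$, and*

$$\Theta(u,\mathcal Q')\le\Gamma^{-2}\Theta(u,\mathcal Q).$$

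*Proof.* By (3.2), $K^{1/(m-1)}\le\lambda'/\lambda\le K^{\max\{1,1/(p-1)\}}$. Hence $(r'/r)^2=\Gamma\lambda/\lambda'\le\vartheta^2$ and $H'/H\le K^{-1/2}\le\vartheta$. Both ratios are bounded below in terms of $K$ and $p$. The excess bound follows from $\mathcal Q'\subset\mathcal Q$ and $E'H'=\Gamma EH$. ∎

### 3.3. Rescaling

Given $\mathcal Q$, define on $Q_1=B_1\times(-1,0)$

$$\tilde u(x,t)=\frac{u(x_0+rx,t_0+Ht)-r\xi x}{r\lambda},$$

and set

$$a(\zeta)=\frac{\mathcal A(\xi+\lambda\zeta)-\mathcal A(\xi)}E,\qquad W(\zeta)=\frac{V(\xi+\lambda\zeta)-V(\xi)}{\sqrt{E\lambda}} .$$

Then $\tilde u_t-\operatorname{div}a(\nabla\tilde u)=rg/E$. Since $E\lambda\cdot r^2H=E^2H^2$, we have

$$\Theta(u,\mathcal Q)=\iint_{Q_1}|W(\nabla\tilde u)|^2 .$$

Relations (3.1)–(3.3) hold with $\mathcal A,V,\psi$ replaced by $a,W,\phi$, where

$$\phi_\zeta(\ell)=(b(\zeta)+\nu\ell)^{p-2}\ell,\qquad b(\zeta)=\frac{\mu+|\xi+\lambda\zeta|}{\mu+|\xi|+\lambda},\qquad \nu=\frac\lambda{\mu+|\xi|+\lambda}.$$

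Moreover,

$$b(0)+\nu=1,\qquad\phi_0(1)=1,\qquad|b(\zeta)-b(0)|\le\nu|\zeta|.\tag{3.4}$$

A *rescaled solution* is a weak solution of $u_t=\operatorname{div}a(\nabla u)$ in $Q_1$, for some such $a$. All estimates for rescaled solutions, including those written with $o(1)$, are uniform in $\mu,\xi,\lambda$.

**Lemma 3.4.** *For all $\zeta,\zeta'$, all $\ell\ge0$ and all $\delta\in(0,1)$:*

(a) $|\zeta|^{\min\{p,2\}}\lesssim1+|W(\zeta)|^2$.

(b) $|\zeta-\zeta'|\le\delta(1+|\zeta|)+C\delta^{1-m}|W(\zeta)-W(\zeta')|^2$.

(c) *If $p\le2$, then* $\phi_\zeta(\ell)\ell\lesssim\ell^2+(1+|W(\zeta)|)^{2-p}\ell^p$.

(d) *If $p\ge2$ and $\nu_*=\nu^{1-2/p}$, then $(\nu_*|\zeta-\zeta'|)^p\lesssim|W(\zeta)-W(\zeta')|^2$ and*

$$\phi_\zeta(\ell)\ell\lesssim\ell^2+|W(\zeta)|^{2-4/p}(\nu_*\ell)^2+(\nu_*\ell)^p .$$

*Proof.* Part (a) follows from $\phi_0(1)=1$, (3.1) and (3.2).

By (3.4), $\phi_\zeta(1+|\zeta|)\approx\phi_0(1+|\zeta|)\ge1$. Therefore $\phi_\zeta(\ell)\gtrsim\delta^{m-1}$ when $\ell\ge\delta(1+|\zeta|)$. This gives (b).

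Part (c) is clear if $b(\zeta)\ge\frac14$. Otherwise we use $\phi_\zeta(\ell)\ell\le\nu^{p-2}\ell^p$, and it suffices to show $\nu^{-1}\lesssim1+|W(\zeta)|$. This is immediate if $\nu\ge\frac14$. If $\nu<\frac14$, then (3.4) gives $|\zeta|\ge1/(2\nu)$. Hence $|W(\zeta)|^2\gtrsim\frac1{2\nu}\phi_0(\frac1{2\nu})\approx\nu^{-2}$.

For (d), the first inequality follows from $\phi_\zeta(\ell)\ge\nu^{p-2}\ell^{p-1}$. The second follows from the first and $b(\zeta)\le1+\nu|\zeta|$. ∎

## 4. Some well known lemmas

The first lemma is the planar elliptic estimate. Its proof combines difference quotients as in [1, 12] with hole filling [29]. We include it because uniformity in the slope is essential.

**Lemma 4.1.** *There is $\alpha\in(0,1)$ such that every $v\in W^{1,p}(B_1)$ for which $\operatorname{div}a(\nabla v)$ is a constant vector satisfies*

$$\|W(\nabla v)\|_{C^{0,\alpha}(B_{1/2})}\lesssim\|W(\nabla v)\|_{L^2(B_1)} .$$

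*Proof.* We undo the change of slope and level. Thus $\sigma=\mathcal A(\nabla v)$ has constant divergence, and we must estimate $V(\nabla v)-V(\xi)$.

Let $B_{2\varrho}\Subset B_1$, and let $\eta$ be a standard cutoff between the concentric balls $B_\varrho$ and $B_{2\varrho}$. Let $\Delta_h$ be a difference quotient in a coordinate direction. For an arbitrary matrix $\xi'$, put $w=\Delta_h(v-\xi'x)$. Testing $\operatorname{div}\Delta_h\sigma=0$ with $\eta^2w$ gives

$$\int\eta^2|\Delta_hV(\nabla v)|^2\lesssim\Big|\int\langle\Delta_h\sigma,w\otimes\nabla\eta^2\rangle\Big| .\tag{4.1}$$

We claim that

$$\int_{B_\varrho}|\nabla V(\nabla v)|^2\lesssim\varrho^{-2}\int_{B_{2\varrho}\setminus B_\varrho}|V(\nabla v)-V(\xi')|^2 .\tag{4.2}$$

*Case $p\ge2$.* Apply (1.2) and Young's inequality in (4.1), and let $h\to0$. The left side of (4.2) is then at most

$$C\int(\mu+|\nabla v|)^{p-2}|\nabla v-\xi'|^2|\nabla\eta|^2,$$

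and (4.2) follows from (3.1).

*Case $p<2$.* The right side of (4.1) equals

$$\Big|\int\langle\sigma-\mathcal A(\xi'),\Delta_{-h}(w\otimes\nabla\eta^2)\rangle\Big|.$$

By Hölder's inequality, this is at most

$$C'(1+\|\eta\Delta_h\nabla v\|_p)\le C''(1+\|\eta\Delta_hV(\nabla v)\|_2),$$

where $C',C''$ may depend on $v,\eta,\xi'$ but not on $h$. Hence $V(\nabla v)\in W^{1,2}_{\rm loc}$ and $v\in W^{2,p}_{\rm loc}$. Letting $h\to0$ gives

$$\int\eta^2|\nabla V(\nabla v)|^2\lesssim\int|\sigma-\mathcal A(\xi')|\big(\eta|\nabla\eta||\nabla^2v|+|\nabla^2\eta^2||\nabla v-\xi'|\big).$$

Since $|\nabla^2v|\lesssim(\mu+|\nabla v|)^{(2-p)/2}|\nabla V(\nabla v)|$, (3.1) yields

$$|\sigma-\mathcal A(\xi')||\nabla^2v|\lesssim|V(\nabla v)-V(\xi')||\nabla V(\nabla v)|.$$

Young's inequality proves (4.2).

Now choose $V(\xi')$ to be the mean of $V(\nabla v)$ over the annulus. Poincaré's inequality and hole filling give

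$$\int_{B_\varrho}|\nabla V(\nabla v)|^2\le\frac C{C+1}\int_{B_{2\varrho}}|\nabla V(\nabla v)|^2.$$

Iterate this, use (4.2) with $\xi'=\xi$ at a fixed radius, and apply Morrey's Dirichlet growth theorem. ∎

The next lemma is a Caccioppoli estimate. The time term is absorbed as in [2].

**Lemma 4.2.** *Let $u$ be a rescaled solution with $\iint_{Q_1}|W(\nabla u)|^2\le\kappa$. There is $c\in\mathbb R^N$ such that*

$$\sup_{-3/4\le t\le0}\|u(t)-c\|_{L^2(B_{3/4})}=o(1)\qquad\text{as }\kappa\to0 .$$

*Proof.* Let $\varphi(\ell)=\phi_0(\ell)\ell$. By (3.2), $\varphi$ is uniformly comparable to a convex doubling function, and $\iint(|\nabla u|+|a(\nabla u)|)=o(1)$.

Fix $\eta_0\in C_c^\infty(B_1)$ with $\eta_0\ge0$ and $\int\eta_0=1$. By the equation, $\int u(t)\eta_0\,dx$ has oscillation $o(1)$ in time. After subtracting a constant from $u$, this mean is itself $o(1)$. The Orlicz–Poincaré inequality and the embedding $W^{1,1}(B_1)\subset L^2(B_1)$ give

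$$\iint_{Q_1}\varphi(|u|)+\int_{-1}^0\|u(t)\|_2\,dt=o(1).$$

Test with $(1+t)^2\eta^2u$, where $\eta\in C_c^\infty(B_1)$ equals $1$ on $B_{3/4}$. By (3.3), the quantity $S=\sup_t\|(1+t)\eta u(t)\|_2$ satisfies

$$S^2\lesssim S\int_{-1}^0\|u(t)\|_2\,dt+\iint_{Q_1}\big(\varphi(|\nabla u|)+\varphi(|u|)\big).$$

Thus $S=o(1)$. ∎

We also use the strong differentiation theorem [16]. If $Z\in L^2_{\rm loc}$, then for almost every $z_0$ the mean of $|Z-Z(z_0)|$ over $B_r(x_0)\times(t_0-H,t_0)$ tends to zero as $r,H\to0$ independently. We call such a point a *strong Lebesgue point*.

## 5. Estimates for time differences

For a rescaled solution, write

$$\sigma=a(\nabla u),\qquad\mathsf W=W(\nabla u),\qquad\tau_su(t)=u(t)-u(t-s).$$

Fix

$$\beta=\min\{p-1,2/p\},\qquad\gamma=\frac\beta{2m+1}.$$

**Proposition 5.1.** *There are $\kappa\in(0,1)$, $C_0>0$ and $k_0\in\mathbb N$ with the following property. If $u$ is a rescaled solution with $\iint_{Q_1}|\mathsf W|^2\le\kappa$, then for $h=2^{-k}$, $k\ge k_0$ and $0<s\le h$,*

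$$\int_{-h^{1-\gamma}}^0\int_{B_{1/2}}|\tau_s\mathsf W|^2\le C_0h^2 .$$

*Proof.* Put

$$\rho_k=\tfrac12+\tfrac1k,\quad B^k=B_{\rho_k},\quad I^k=(-\rho_k,0],\quad h=2^{-k},\quad L=h^{1-\gamma}.$$

Define $A_{k_0}=\frac12$ and $A_{k+1}=A_k+2^{-k\gamma/2}$. We take $k_0\ge8$ so large that $A_k\le1$ and $2L\le\rho_k-\rho_{k+1}$ for all $k\ge k_0$.

Let $c_0>0$ be a structural constant such that $2\langle a(\zeta)-a(\zeta'),\zeta-\zeta'\rangle\ge c_0|W(\zeta)-W(\zeta')|^2$, and set $C_0=8/c_0$. We prove by induction that, for all $0<s\le h$:

(i) $\displaystyle\int_{B^k}|\tau_su(t)|^2\le A_kh^2$ for all $t\in I^k$;

(ii) $\displaystyle\int_J\int_{B^k}|\tau_s\mathsf W|^2\le C_0h^2$ for all intervals $J\subset I^k$ with $|J|\le L$;

(iii) $\displaystyle\int_J\int_{B^k}|\mathsf W|^2\le A_k^2h$ for all intervals $J\subset I^k$ with $|J|=h$.

The induction step will require only that $k_0$ be large. Once $k_0$ is fixed, Lemma 4.2 lets us choose $\kappa$ so that (i)–(iii) hold for $k=k_0$. Assume now that they hold for $k$.

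**Step 1: the lateral flux.** Let $s\le h$ and $|J|\le2L$. Suppose that $J$ and a translate $J+\varsigma$ both lie in $I^k$. We claim that

$$\int_J\int_{B^k}|\tau_s\sigma(t+\varsigma)|\,|\tau_su(t)|\,dx\,dt\lesssim h^{2+2\gamma}.\tag{5.1}$$

Write $\zeta=\nabla u(t+\varsigma)$ and $\ell=|\tau_su(t)|$. Integrals in this step are over $B^k\times J$. By (i) and (iii),

$$\iint\ell^2\lesssim Lh^2,\qquad\iint(1+|W(\zeta)|)^2\lesssim L .$$

If $p\le2$, Lemma 3.4(c) and Hölder's inequality give $\iint\phi_\zeta(\ell)\ell\lesssim Lh^p$.

If $p>2$, we use the planar interpolation inequality

$$\|w\|_{L^p(B^k)}\lesssim\varrho\|\nabla w\|_{L^p(B^k)}+\varrho^{2/p-1}\|w\|_{L^2(B^k)},\qquad0<\varrho\le1 .$$

Take $w=\nu_*\tau_su(t)$ and $\varrho=h^{1/2}$. By Lemma 3.4(d), (i) and (ii),

$$\iint(\nu_*\ell)^p\lesssim h^{2+p/2}+Lh^{1+p/2}\lesssim Lh^{1+p/2}.$$

Lemma 3.4(d) and Hölder's inequality now give $\iint\phi_\zeta(\ell)\ell\lesssim Lh^{1+2/p}$.

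In both cases, $\iint\phi_\zeta(\ell)\ell\lesssim h^{2+\beta-\gamma}$. Apply (3.3) with $K=h^{2\gamma}$ and use (ii). The left side of (5.1) is at most a constant times

$$h^{2+2\gamma}+h^{-2\gamma(m-1)}h^{2+\beta-\gamma}=2h^{2+2\gamma}.$$

**Step 2: almost monotonicity.** Choose $\eta\in C_c^\infty(B^k)$ with $0\le\eta\le1$, $\eta=1$ on $B^{k+1}$, and $|\nabla\eta|\lesssim k^2\lesssim h^{-\gamma}$. Write $\|w\|_\eta^2=\int\eta|w|^2$.

Test the equation for $\tau_su$ with $\eta\tau_su$. By (5.1), whenever $t_1,t_2\in I^k$ and $0\le t_2-t_1\le2L$,

$$\|\tau_su(t_2)\|_\eta^2+c_0\int_{t_1}^{t_2}\|\tau_s\mathsf W\|_\eta^2\,dt\le\|\tau_su(t_1)\|_\eta^2+Ch^{2+\gamma}.\tag{5.2}$$

For large $k_0$, the right side is at most $2h^2=c_0C_0(h/2)^2$. This proves (ii) for $k+1$.

**Step 3: second differences.** Let $s\le h/2$, $t\in I^{k+1}$ and $J=(t-L,t)$. For $t'\in J$, the equation gives

$$\tau_s^2u(t')=\operatorname{div}\int_0^s\tau_s\sigma(t'-\varsigma)\,d\varsigma .$$

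For almost every $t'$ we may test this with $\eta\tau_s^2u(t')$, obtaining

$$\|\tau_s^2u(t')\|_\eta^2\le\int_0^s\int_{B^k}|\tau_s\sigma(t'-\varsigma)|\big(|\tau_s^2\nabla u(t')|+|\nabla\eta||\tau_s^2u(t')|\big)\,dx\,d\varsigma .\tag{5.3}$$

By (3.3) with $K=1$ and the triangle inequality,

$$|a(\zeta_1)-a(\zeta_2)||\zeta_3-\zeta_4|\lesssim\sum_{i=2}^4|W(\zeta_1)-W(\zeta_i)|^2 .$$

Thus the first product in (5.3) is bounded by a fixed number of terms $|\mathsf W(t'-s_1)-\mathsf W(t'-s_2)|^2$, with $s_1,s_2\in[0,h]$ independent of $t'$. By (ii), each has integral $\lesssim h^2$ over $B^k\times J$. By (5.1), the second product has integral $\lesssim h^{2+\gamma}$. Consequently,

$$\frac1L\int_J\|\tau_s^2u(t')\|_\eta^2\,dt'\lesssim\frac{h^3}L=h^{2+\gamma}.\tag{5.4}$$

**Step 4: halving the step.** With the same $s,t,J$, (5.2) and the parallelogram law give, for $t'\in J$,

$$
\begin{aligned}
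4\|\tau_su(t)\|_\eta^2&\le2\|\tau_su(t')\|_\eta^2+2\|\tau_su(t'-s)\|_\eta^2+Ch^{2+\gamma}\\
&=\|\tau_{2s}u(t')\|_\eta^2+\|\tau_s^2u(t')\|_\eta^2+Ch^{2+\gamma}.
\end{aligned}
$$

Average over $J$ and use (i) and (5.4). We obtain

$$\|\tau_su(t)\|_\eta^2\le(A_k+Ch^\gamma)(h/2)^2.$$

For large $k_0$, this proves (i) for $k+1$.

**Step 5: the energy bound.** Let $J\subset I^{k+1}$ have length $h/2$. By (iii), at least one of the intervals $J$ and $J-h/2$ carries an integral of $|\mathsf W|^2$ no larger than $A_k^2h/2$. The triangle inequality and (ii) with $s=h/2$ give

$$\Big(\frac2h\int_J\int_{B^k}|\mathsf W|^2\Big)^{1/2}\le A_k+(2C_0h)^{1/2}\le A_{k+1}$$

for large $k_0$. This closes the induction, and (ii) proves the proposition. ∎

From now on $\kappa$ is fixed. We measure the distance from stationarity by

$$D(\theta)=\frac1{\theta^2}\min_{Z\in L^2(B_{1/2})}\int_{-\theta}^0\int_{B_{1/2}}|\mathsf W(x,t)-Z(x)|^2\,dx\,dt .$$

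**Corollary 5.2.** *Let $u$ and $h$ be as in Proposition 5.1. If $\theta_j\in[h,h^{1-\gamma}]$ and $\theta_{j+1}\le\vartheta\theta_j$, then*

$$\sum_jD(\theta_j)\lesssim1.$$

*Moreover, $D(\theta)\lesssim1$ for every $\theta\in(0,1]$.*

*Proof.* Norms are taken in $L^2(B_{1/2})$. Put $\mathsf W_h(t)=h^{-1}\int_0^h\mathsf W(t-s)\,ds$, so that $\partial_t\mathsf W_h=\tau_h\mathsf W/h$. Proposition 5.1 gives

$$\int_{-h^{1-\gamma}}^0\|\mathsf W-\mathsf W_h\|^2\le C_0h^2,\qquad\int_{-h^{1-\gamma}}^0\|\partial_t\mathsf W_h\|^2\le C_0 .$$

Take $Z=\mathsf W_h(-\theta_j)$. By Cauchy–Schwarz and Fubini,

$$D(\theta_j)\le\frac{2C_0h^2}{\theta_j^2}+2\int_{-\theta_j}^0\frac{|t|}{\theta_j}\|\partial_t\mathsf W_h(t)\|^2\,dt .$$

Both $\sum_jh^2/\theta_j^2$ and $\sum_{j:\theta_j\ge|t|}|t|/\theta_j$ are bounded by geometric series. This proves the first assertion.

For small $\theta$, the second follows by choosing a dyadic $h\in(\theta/2,\theta]$. For the remaining $\theta$, take $Z=0$. ∎

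## 6. Decay estimate for the homogeneous system

In this section, $u$ solves $u_t=\operatorname{div}\mathcal A(\nabla u)$ in an intrinsic cylinder $\mathcal Q$.

### 6.1. Almost stationary cylinders

**Lemma 6.1.** *There are $\delta_1>0$ and $M_1$ with the following property. Suppose that $\Theta(u,\mathcal Q)\le\kappa$ and*

$$\min_{Z\in L^2(B_r(x_0))}\iint_{\mathcal Q}|V(\nabla u)-Z(x)|^2\le\delta_1E^2H^2 .\tag{6.1}$$

*Then $\mathcal Q$ has an $M_1$-successor $\mathcal Q'$ with $E'=E/2$ and $\Theta(u,\mathcal Q')\le\kappa$.*

*Proof.* Rescale to $Q_1$. Here $o(1)$ refers to $\delta_1\to0$. By (6.1), there is a time slice $w=u(\cdot,t_*)\in W^{1,p}(B_1)$ such that

$$\iint_{Q_1}|W(\nabla u)-W(\nabla w)|^2\le4\delta_1,\qquad\int_{B_1}|W(\nabla w)|^2\lesssim1 .\tag{6.2}$$

Fix $\chi\in C_c^\infty(-1,0)$ with $\chi\ge0$ and $\int\chi=1$. Then

$$\operatorname{div}\int\chi\,a(\nabla u)\,dt=U,\qquad U:=-\int\chi'(u-w)\,dt .$$

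Let $c$ be the mean of $U$ over $B_1$. The Sobolev–Poincaré inequality, (6.2) and Lemma 3.4(a),(b) give

$$\|U-c\|_{L^2(B_1)}\lesssim\iint_{Q_1}|\nabla u-\nabla w|=o(1).$$

Let $v\in w+W_0^{1,p}(B_1)$ solve $\operatorname{div}a(\nabla v)=c$, and put $X=\int_{B_1}|W(\nabla w)-W(\nabla v)|^2$. Testing with $w-v$ gives

$$X\lesssim\iint_{Q_1}|a(\nabla w)-a(\nabla u)||\nabla w-\nabla v|+\|U-c\|_2\|w-v\|_2 .$$

By (3.3) with $K$ large, the first term is at most $\varepsilon X+C_\varepsilon\delta_1$, for any $\varepsilon>0$. Also,

$$\|w-v\|_2\lesssim\|\nabla w-\nabla v\|_1\lesssim1+X.$$

Hence $X=o(1)$.

Lemma 4.1 applies to $v$. With $\zeta=\nabla v(0)$, it gives

$$|\zeta|+|a(\zeta)|\lesssim1,\qquad|W(\nabla v(x))-W(\zeta)|\lesssim|x|^\alpha\quad\text{in }B_{1/2}.$$

Define $\mathcal Q'$ by $\xi'=\xi+\lambda\zeta$, $E'=E/2$ and $r'=\theta r$. By (3.4), $\phi_\zeta(1)\approx1$. Since $\phi_\zeta(\lambda'/\lambda)=\frac12$, we have $\lambda'\approx\lambda$ and $H'\approx\theta^2H$. Thus $\mathcal Q'$ is a successor for small $\theta$, and

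$$\Theta(u,\mathcal Q')\lesssim\theta^{2\alpha}+\theta^{-4}(\delta_1+X).$$

Choose first $\theta$ and then $\delta_1$ small. ∎

### 6.2. Counting the remaining cylinders

**Proposition 6.2.** *There is $M_2$ such that, if $\Theta(u,\mathcal Q)\le\kappa$, then $\mathcal Q$ has an $M_2$-successor $\mathcal Q'$ with*

$$E'=E/2,\qquad\Theta(u,\mathcal Q')\le\kappa/16 .$$

*Proof.* Starting from $\mathcal Q_0=\mathcal Q$, we construct successors $\mathcal Q_j$ with excess at most $\kappa$. Call $j$ *good* if $\mathcal Q_j$ satisfies (6.1), and *bad* otherwise.

- At a good index, use Lemma 6.1. Then $E_{j+1}=E_j/2$.
- At a bad index, use Lemma 3.3 with $K=2$ and $\Gamma=1$. Then $E_{j+1}=2E_j$.

Each step is an $M$-successor for a fixed $M$.

Let $D$ be the function of Corollary 5.2 for the rescaling of $u$ on $\mathcal Q$. Fix $j_1$ with $\vartheta^{j_1}\le\frac12$. If $j\ge j_1$ is bad, then $r_j\le r/2$, and a change of variables gives

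$$\delta_1E_j^2\le E^2D(H_j/H).\tag{6.3}$$

Since $D\lesssim1$ and the flux level decreases at good indices, it follows that $E_j\le C_1E$ for every $j$.

Let $h=2^{-k}$ be small, and let $\mathcal J$ be the set of indices with $H_j/H\in[h,h^{1-\gamma}]$. These indices are consecutive. They lie between $j_1$ and $C\log(1/h)$, and

$$\#\mathcal J\ge\frac{\gamma\log(1/h)}{\log M}-1 .\tag{6.4}$$

Put $\varepsilon=4^{-m}/2$, and suppose that $E_j>\varepsilon E$ for every $j\in\mathcal J$. By (6.3) and Corollary 5.2, $\mathcal J$ contains at most $C/(\delta_1\varepsilon^2)$ bad indices. A run of consecutive good indices in $\mathcal J$ has length at most $1+\log_2(C_1/\varepsilon)$. Thus $\#\mathcal J$ is bounded independently of $h$. This contradicts (6.4) for a sufficiently small $h$ depending only on the structural constants.

Therefore $E_j\le\varepsilon E$ for some $j\le j_*$, where $j_*$ is a structural constant. Apply Lemma 3.3 to $\mathcal Q_j$ with $\Gamma=4$ and $K=E/(2E_j)\in[4^m,2^{j_*}]$. ∎

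## 7. Proof of Theorems 2.1 and 2.2 – Gradient estimates in the plane

Let $u$ now solve (1.1), with $f\in L^q(\Omega)$.

### 7.1. Comparison estimate

**Lemma 7.1.** *There is $M$ such that every intrinsic cylinder $\mathcal Q\Subset\Omega_T$ with $\Theta(u,\mathcal Q)\le\kappa/4$ has an $M$-successor satisfying*

$$\Theta(u,\mathcal Q')\le\kappa/4,\qquad E'\le\tfrac12E+C\,\mathbf F(x_0,r).$$

*Proof.* Let $\delta_2>0$ be chosen below. If $\mathbf F(x_0,r)>\delta_2E$, use Lemma 3.3 with $K=2$ and $\Gamma=1$. Then $E'=2E\le2\mathbf F(x_0,r)/\delta_2$.

Otherwise, let $v$ solve the homogeneous system in $\mathcal Q$, with $v=u$ on the parabolic boundary. Rescale both functions to $Q_1$, and put

$$X=\iint_{Q_1}|W(\nabla u)-W(\nabla v)|^2.$$

The rescaled datum has $L^q(B_1)$ norm $\lesssim\delta_2$ on almost every time slice. By our choice of $q$, we have $W_0^{1,\min\{p,2\}}(B_1)\subset L^{q'}(B_1)$. Testing with $u-v$ and using Lemma 3.4(a) therefore gives

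$$X\lesssim\delta_2\int_{-1}^0\|\nabla u-\nabla v\|_{\min\{p,2\}}\,dt\lesssim\delta_2(1+X).$$

For small $\delta_2$ we get $X\lesssim\delta_2$, and hence $\Theta(v,\mathcal Q)\le\kappa/2+2X\le\kappa$.

Let $\mathcal Q'$ be given by Proposition 6.2 applied to $v$. Then $E'=E/2$, and

$$\Theta(u,\mathcal Q')\le\kappa/8+2M_2^4X\le\kappa/4$$

once $\delta_2$ is small enough. ∎

### 7.2. Iteration

**Lemma 7.2.** *Suppose that $\mathcal Q\Subset\Omega_T$, that $\Theta(u,\mathcal Q)\le\kappa/4$, and that the vertex $z_0$ is a strong Lebesgue point of $V(\nabla u)$. Then*

$$|\mathcal A(\nabla u(z_0))-\mathcal A(\xi)|\lesssim E+\mathbf P(x_0,2r).$$

*Proof.* We may assume that the potential is finite. Lemma 7.1 gives a sequence of successors $\mathcal Q_j$, with $\mathcal Q_0=\mathcal Q$, such that

$$\Theta(u,\mathcal Q_j)\le\kappa/4,\qquad E_{j+1}\le\tfrac12E_j+C\,\mathbf F(x_0,r_j).\tag{7.1}$$

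We have $\mathbf F(x_0,r_j)\lesssim\mathbf F(x_0,\varrho)$ for $\varrho\in[r_j,2r_j]$, and these intervals have bounded overlap. Summing (7.1) gives

$$\sum_j|\mathcal A(\xi_{j+1})-\mathcal A(\xi_j)|\lesssim\sum_jE_j\lesssim E+\mathbf P(x_0,2r).$$

In particular, $E_j\to0$, while $\xi_j$ and $\lambda_j$ remain bounded. The mean of $|V(\nabla u)-V(\xi_j)|^2$ over $\mathcal Q_j$ is at most $E_j\lambda_j$, which tends to zero. Since $r_j,H_j\to0$, the strong Lebesgue point property implies $\xi_j\to\nabla u(z_0)$. ∎

### 7.3. Proof of Theorem 2.2

Take $\xi=0$ and $\lambda\ge1$, so that $E\approx\lambda^{p-1}$. Put $r^2=R^2\min\{1,E/\lambda\}$. Then $\mathcal Q\subset Q_R(z_0)$ and $EH=R^2\min\{\lambda,E\}$. Hence $\Theta(u,\mathcal Q)\le\kappa/4$ whenever

$$\lambda\ge C\Big(\frac1{|Q_R|}\iint_{Q_R(z_0)}(1+|\nabla u|)^p\Big)^{d/p}.\tag{7.2}$$

Choose equality in (7.2). Lemma 7.2 and the bound $|\xi'|^{p-1}\lesssim1+|\mathcal A(\xi')|$ give (2.1).

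Now suppose that $\varpi(R):=\sup_{x\in\Omega}\mathbf P(x,R)\to0$. For vertices $z_0$ in a compact subset of $\Omega_T$, we can use the same small $R$ and the same $\lambda$ in (7.2). The sequence (7.1) exists at every such vertex, whether or not it is a Lebesgue point. It satisfies

$$
E_j\le2^{-j}E_0+C\sum_{i<j}2^{i-j}\varpi(2\vartheta^iR),\qquad r_j\ge M^{-j}r_0,\qquad H_j\ge M^{-j}H_0 .\tag{7.3}
$$

Let $z_1$ be a strong Lebesgue point in

$$\tfrac12\mathcal Q_j:=B_{r_j/2}(x_0)\times(t_0-H_j/4,t_0).$$

The intrinsic cylinder with vertex $z_1$, radius $r_j/2$, slope $\xi_j$ and level $\lambda_j$ lies in $\mathcal Q_j$. Its excess is at most $4\kappa$. Apply Lemma 3.3 with $K=4^m$ and $\Gamma=4$, and then Lemma 7.2. We obtain

$$\operatorname*{ess\,sup}_{\frac12\mathcal Q_j}|\mathcal A(\nabla u)-\mathcal A(\xi_j)|\lesssim E_j+\varpi(\vartheta^jR).\tag{7.4}$$

By (7.3), the right side tends to zero uniformly in $z_0$. Moreover, $\frac12\mathcal Q_j$ contains $Q_{cM^{-j}}(z_0)$, with $c>0$ independent of $j$ and $z_0$. Thus $\mathcal A(\nabla u)$ has a continuous representative.

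By (2.1), $\nabla u$ is locally bounded. On bounded sets, (1.2) gives

$$|\xi-\xi'|^{m-1}\le C'|\mathcal A(\xi)-\mathcal A(\xi')|,\tag{7.5}$$

where $C'$ also depends on the bound. Hence $\nabla u$ is continuous. ∎

### 7.4. Proof of Theorem 2.1 and Corollary 2.3

If $f\in L^s$ with $s>2$, then $\varpi(R)\lesssim\|f\|_sR^{1-2/s}$. By (7.3), the right side of (7.4) decays geometrically in $j$. Since $\frac12\mathcal Q_j\supset Q_{cM^{-j}}(z_0)$, the flux $\mathcal A(\nabla u)$ is locally Hölder continuous. By (7.5), so is $\nabla u$, with the stated dependence of the exponent.

For the corollary, rearrangement gives

$$\varpi(R)\le\int_0^R\big[(|f|^q)^{**}(\pi r^2)\big]^{1/q}\,dr .$$

Since $q<2$, this integral converges when $f\in L^{2,1}$, by Hardy's inequality for decreasing functions (see [19]). Hence $\varpi(R)\to0$, and Theorem 2.2 applies. ∎

## 8. Proof of Theorem 2.4 – A singularity in finite time

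We first construct a self-similar map and a flux satisfying $u_t=\operatorname{div}\Sigma$. We then show that $\Sigma=DF(\nabla u)$ for a suitable convex $F$.

### 8.1. The map and its flux

For $e\in S^2$, set

$$Y(e)=\sqrt{\tfrac32}\big(e\otimes e-\tfrac13I\big),\qquad Z_1(e)=Y(e)\otimes e,\qquad Z_2(e)=\nabla_{S^2}Y(e).$$

Then $\Delta_{S^2}Y=-6Y$. With $c=e\cdot e'$, we have $\langle Y(e),Y(e')\rangle=\frac12(3c^2-1)$. This identity and its tangential derivatives give

$$
\begin{gathered}
\langle Z_1(e),Z_1(e')\rangle=\tfrac12c(3c^2-1),\qquad\langle Z_1(e),Z_2(e')\rangle=3c(1-c^2),\\
\langle Z_2(e),Z_2(e')\rangle=6c^3 .
\end{gathered}\tag{8.1}
$$

Let $\varepsilon\in(0,1)$ be small. For $0\le\rho\le1$, put $\omega(\rho)=1+\varepsilon-\rho^2$ and define

$$
\begin{aligned}
X_2&=\int_0^\rho\omega^{1/8},&X_1&=X_2+\rho(1-\rho^2)X_2',\\
S_1&=64\int_0^\rho\omega^{-3/4},&S_2&=2S_1+\rho(1-\rho^2)S_1'-\rho^3X_2' .
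\end{aligned}
$$

For $y=\rho e\in\overline{B_1}\subset\mathbb R^3$, set

$$X(y)=X_1Z_1+X_2Z_2,\qquad\Sigma(y)=S_1Z_1+\tfrac16S_2Z_2,\qquad\Phi_0(y)=\int_0^\rho(S_1X_1'+S_2X_2').$$

These three functions are smooth on $\overline{B_1}$. Indeed, $\rho^3Z_1$ and $\rho(2Z_1+Z_2)=\nabla_y(\rho^2Y)$ are polynomials in $y$. The functions $X_i,S_i$ are odd and analytic in $\rho$, and both $X_1-2X_2$ and $3S_1-S_2$ are $O(\rho^3)$.

For $t\le0$ and $(x,t)\ne(0,0)$, define

$$y=\frac x{\sqrt{|x|^2-2t}},\qquad u(x,t)=|x|X_2(|y|)\,Y(x/|x|).$$

Equivalently, $u=\sqrt{|x|^2-2t}\;(X_2/\rho)\,\rho^2Y$, so $u$ is smooth away from $(0,0)$. Since $|x|\,\partial_{|x|}\rho=\rho(1-\rho^2)$ and $\partial_t\rho=\rho^3/|x|^2$, we find

$$
\nabla u=X(y),\qquad
u_t=\frac{\rho^3X_2'}{|x|}Y=\frac{\rho(1-\rho^2)S_1'+2S_1-S_2}{|x|}Y=\operatorname{div}_x\Sigma(y).\tag{8.2}
$$

Also $u(x,0)=X_2(1)|x|Y(x/|x|)$. Thus $u$ has properties 1 and 2 of the theorem.

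### 8.2. The convexity inequality

**Lemma 8.1.** *For sufficiently small $\varepsilon$, there is $c_1>0$ such that, for all $y,\bar y\in\overline{B_1}$,*

$$\Phi_0(\bar y)-\Phi_0(y)-\langle\Sigma(y),X(\bar y)-X(y)\rangle\ge c_1|y-\bar y|^2 .\tag{8.3}$$

*Proof.* Write $y=\rho e$, $\bar y=\bar\rho e'$ and $c=e\cdot e'$. By (8.1) with $e'=e$, the left side of (8.3) equals $\mathrm I+\mathrm{II}$, where

$$
\mathrm I=\int_\rho^{\bar\rho}\!\int_\rho^{v}\big(S_1'(w)X_1'(v)+S_2'(w)X_2'(v)\big)\,dw\,dv,\qquad
\mathrm{II}=\langle\Sigma(\rho e),X(\bar\rho e)-X(\bar\rho e')\rangle .
$$

*Estimate of* I. Differentiating and using $1-\rho^2\le\omega$ gives

$$X_1'=X_2'\Big(2-3\rho^2-\frac{\rho^2(1-\rho^2)}{4\omega}\Big)\ge-\frac54X_2'.$$

Similarly,

$$S_2'=S_1'\Big(3-\frac32\rho^2-\frac{3\varepsilon\rho^2}{2\omega}\Big)+X_2'\Big(\frac{\rho^4}{4\omega}-3\rho^2\Big).$$

Since $S_1'=64\,\omega^{-7/8}X_2'$, it follows that

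$$\frac{S_2'-\frac54S_1'}{X_2'}\ge64\,\omega^{-7/8}\Big(\frac14-\frac{3\varepsilon}{2\omega}\Big)+\frac{\rho^4}{4\omega}-3 .$$

Recall that $\varepsilon\le\omega\le2$. If $\omega\ge12\varepsilon$, the right side is at least $8\cdot2^{-7/8}-3\ge1$. If $\omega<12\varepsilon$ and $\varepsilon$ is small, then $\rho^4\ge\frac12$, and the right side is at least

$$-80\varepsilon^{-7/8}+\frac1{96\varepsilon}-3 .$$

Fix $\varepsilon$ so small that this is also at least $1$.

As $S_1'>0$, the integrand of I is at least $X_2'(w)X_2'(v)\ge\varepsilon^{1/4}$. For either order of $\rho$ and $\bar\rho$, this gives

$$\mathrm I\ge\tfrac12\varepsilon^{1/4}(\rho-\bar\rho)^2 .$$

*Estimate of* II. Evaluate $S_i$ at $\rho$ and $X_i$ at $\bar\rho$. By (8.1),

$$\mathrm{II}=(1-c)\Big[S_1X_1+S_2X_2-\frac{c+c^2}2(3S_1-S_2)(2X_2-X_1)\Big].$$

Concavity of $X_2$ gives $X_2\le X_1\le2X_2$. Since $S_1(\rho)\ge32\rho$ and $\rho^3X_2'(\rho)\le2\rho$, we have $S_2\ge\frac32S_1$. Finally, $-\frac18\le\frac{c+c^2}2\le1$.

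If $S_2\le3S_1$, the bracket is at least $2(S_2-S_1)X_2\ge S_1X_2$. If $S_2>3S_1$, it is at least $(S_1+\frac78S_2)X_2\ge S_1X_2$. Hence

$$\mathrm{II}\ge32\,\varepsilon^{1/8}\rho\bar\rho\,(1-c).$$

The lemma follows because $|y-\bar y|^2=(\rho-\bar\rho)^2+2\rho\bar\rho(1-c)$. ∎

### 8.3. Construction of the integrand

The following extension argument follows the method of [27].

**Lemma 8.2.** *Let $\mathbb E$ be a finite-dimensional Euclidean space. Suppose that $X,\Sigma:\overline{B_1}\to\mathbb E$ and $\Phi_0:\overline{B_1}\to\mathbb R$ are smooth and satisfy (8.3). For every $p\in(1,\infty)$ there is $F\in C^\infty(\mathbb E)$ satisfying (2.2) and $DF\circ X=\Sigma$.*

*Proof.* **Step 1: a local extension.** Adding (8.3) to its symmetric counterpart gives

$$\langle\Sigma(y)-\Sigma(\bar y),X(y)-X(\bar y)\rangle\ge2c_1|y-\bar y|^2 .$$

Since $\Sigma$ is Lipschitz, $X$ is bi-Lipschitz and hence a smooth embedding. The left side of (8.3) is minimal at $\bar y=y$, so $d\Phi_0=\langle\Sigma,dX\rangle$.

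Extend the three functions smoothly to a slightly larger ball, and put $\mathcal K=X(\overline{B_1})$. A tubular neighbourhood provides a smooth map $\pi$ near $\mathcal K$ with $\pi\circ X=\mathrm{id}$. For $A>0$, define

$$\Phi(\xi)=\Phi_0(\pi\xi)+\langle\Sigma(\pi\xi),\xi-X(\pi\xi)\rangle+A|\xi-X(\pi\xi)|^2 .$$

Then $\Phi\circ X=\Phi_0$ and $D\Phi\circ X=\Sigma$ on $\overline{B_1}$.

By (8.3) and Taylor's formula, $D^2\Phi$ is uniformly positive on the tangent spaces of $\mathcal K$, independently of $A$. On $\mathcal K$, the Hessian of $|\xi-X(\pi\xi)|^2$ is nonnegative, and its kernel is exactly the tangent space. By compactness, we can fix $A$ so large that $D^2\Phi$ is positive definite on $\mathcal K$.

There are now a compact neighbourhood $\mathcal K'$ of $\mathcal K$ and $c_2>0$ such that

$$\Phi(\xi')-\Phi(\xi)-\langle D\Phi(\xi),\xi'-\xi\rangle\ge c_2|\xi'-\xi|^2\qquad\text{for }\xi,\xi'\in\mathcal K'.\tag{8.4}$$

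For nearby pairs this follows from the Hessian bound. For the remaining pairs it follows from (8.3) by continuity, after shrinking $\mathcal K'$.

**Step 2: a global extension.** Let $G(\xi)=(1+|\xi|^2)^{p/2}$, which satisfies (2.2). By (8.4), for small $\delta>0$ the function $\Psi=\Phi-\delta G$ lies, on $\mathcal K'$, above its tangent plane at each point of $\mathcal K'$. The supremum $\Psi_0$ of these planes is convex and Lipschitz, and equals $\Psi$ on $\mathcal K'$.

Choose $A_1>\operatorname{Lip}\Psi_0$ and then $A_2$ large. The convex function

$$\Psi_1(\xi)=\max\{\Psi_0(\xi),A_1|\xi|-A_2\}$$

equals $\Psi$ on $\mathcal K'$, and equals $A_1|\xi|-A_2$ outside a compact set.

Let $\Psi_2$ be a mollification of $\Psi_1$. Choose $\chi\in C_c^\infty(\operatorname{int}\mathcal K')$ equal to $1$ near $\mathcal K$, and set

$$F=\delta G+\Psi_2+\chi(\Psi-\Psi_2).$$

Then $F$ is smooth and equals $\Phi$ near $\mathcal K$, so $DF\circ X=\Sigma$.

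The last term has fixed compact support and tends to zero in $C^2$ with the mollification radius. Since $\Psi_2$ is convex, a small radius gives the lower bound in (2.2). The upper bound follows from

$$|D^2\Psi_2(\xi)|\le C(1+|\xi|)^{-1}\le C(1+|\xi|)^{p-2}. \qquad∎$$

By Lemmas 8.1 and 8.2 and (8.2), we have $u_t=\operatorname{div}DF(\nabla u)$ for $t<0$. This proves Theorem 2.4. ∎

## References

[1] E. Acerbi, N. Fusco, Regularity for minimizers of non-quadratic functionals: the case $1<p<2$, *J. Math. Anal. Appl.* 140 (1989).

[2] K. Adimurthi, W. Kim, Borderline gradient regularity estimates for quasilinear parabolic systems with data independent of time, arXiv preprint, July 2023.

[3] P. Andrade, K. Moring, Calderón–Zygmund estimates for parabolic systems with $p$-growth and non-divergence data, arXiv:2608.20070.

[4] C. A. Antonini, Schauder estimates for quasilinear parabolic equations with general Orlicz growth, arXiv:2610.27426.

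[5] F. Bäuerlein, Partial gradient regularity for parabolic systems with degenerate diffusion and Hölder continuous coefficients, arXiv:2407.17837.

[6] V. Bögelein, F. Duzaar, U. Gianazza, N. Liao, C. Scheven, Schauder estimates for parabolic $p$-Laplace systems, arXiv:2507.15722.

[7] V. Bögelein, F. Duzaar, G. Mingione, The regularity of general parabolic systems with degenerate diffusion, *Mem. Amer. Math. Soc.* 221 (2013).

[8] J. Burczak, P. Kaplický, Evolutionary, symmetric $p$-Laplacian. Interior regularity of time derivatives and its consequences, *Commun. Pure Appl. Anal.* 15 (2016).

[9] S.-S. Byun, Y. Youn, Potential estimates for elliptic systems with subquadratic growth, *J. Math. Pures Appl.* 131 (2019).

[10] E. DiBenedetto, A. Friedman, Hölder estimates for nonlinear degenerate parabolic systems, *J. Reine Angew. Math.* 357 (1985).

[11] L. Diening, F. Ettwein, Fractional estimates for non-differentiable elliptic systems with general growth, *Forum Math.* 20 (2008).

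[12] L. Diening, P. Kaplický, $L^q$ theory for a generalized Stokes system, *Manuscripta Math.* 141 (2013).

[13] L. Diening, P. Kaplický, S. Schwarzacher, BMO estimates for the $p$-Laplacian, *Nonlinear Anal.* 75 (2012).

[14] J. Frehse, S. Schwarzacher, On regularity of the time derivative for degenerate parabolic systems, *SIAM J. Math. Anal.* 47 (2015).

[15] J. Frehse, G. A. Seregin, Full regularity for a class of degenerated parabolic systems in two spatial variables, *Manuscripta Math.* 99 (1999).

[16] B. Jessen, J. Marcinkiewicz, A. Zygmund, Note on the differentiability of multiple integrals, *Fund. Math.* 25 (1935).

[17] P. Kaplický, J. Málek, J. Stará, Global-in-time Hölder continuity of the velocity gradients for fluids with shear-dependent viscosities, *NoDEA* 9 (2002).

[18] T. Kuusi, G. Mingione, Borderline gradient continuity for nonlinear parabolic systems, *Math. Ann.* 360 (2014).

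[19] T. Kuusi, G. Mingione, A nonlinear Stein theorem, *Calc. Var. Partial Differential Equations* 51 (2014).

[20] T. Kuusi, G. Mingione, Partial regularity and potentials, *J. Éc. polytech. Math.* 3 (2016).

[21] J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, Paris, 1969.

[22] C. Mooney, Finite time blowup for parabolic systems in two dimensions, *Arch. Ration. Mech. Anal.* 223 (2017).

[23] S. Müller, M. O. Rieger, V. Šverák, Parabolic systems with nowhere smooth solutions, *Arch. Ration. Mech. Anal.* 177 (2005).

[24] J. Nečas, V. Šverák, On regularity of solutions of nonlinear parabolic systems, *Ann. Scuola Norm. Sup. Pisa Cl. Sci.* (4) 18 (1991).

[25] J. Ok, G. Scilla, B. Stroffolini, Partial regularity for degenerate parabolic systems with general growth via caloric approximations, arXiv:2307.14779.

[26] J. Stará, O. John, Some (new) counterexamples of parabolic systems, *Comment. Math. Univ. Carolin.* 36 (1995).

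[27] V. Šverák, X. Yan, A singular minimizer of a smooth strongly convex functional in three dimensions, *Calc. Var. Partial Differential Equations* 10 (2000).

[28] V. Šverák, X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, *Proc. Natl. Acad. Sci. USA* 99 (2002).

[29] K.-O. Widman, Hölder continuity of solutions of elliptic systems, *Manuscripta Math.* 5 (1971).
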